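\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\FPdim}{FPdim}
\newcommand{\sub}{\subsection}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\title[Integral models]{Integral Models of Fusion Categories at Every Prime}
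\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every fusion category is shown to have, at every prime $p$, an integral model
whose reduction modulo $p$ is a finite tensor category. This extends Brauer's
reduction of group representations to all fusion categories. Module categories
reduce to exact module categories, which answers two questions of Etingof and
Gelaki.
\end{abstract}
\maketitle

\section*{Introduction}
We prove that every fusion category can be reduced modulo every prime, provided
that the reduction is not required to be semisimple.

For a finite group $G$ this is the starting point of modular representation
theory. The category of finitely generated $\mathbb Z_pG$-modules has the
ordinary representations of $G$ as generic fibre and the modular ones as special
fibre. In general, let $\cC$ be a fusion category over $\Qb$ and $O$ the ring of
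integers of a finite extension of $\Qp$. A \emph{model} of $\cC$ over $O$ is the
category $\cT$ of finitely presented modules over an $O$-algebra $E$, free of
finite rank over $O$, with an $O$-bilinear right exact monoidal structure such that:
\begin{enumerate}
\item[(a)] the unit is free over $O$, and the projective objects are rigid and
are closed under tensor products and duals;
\item[(b)] $\cT\ot\Qb$ is tensor equivalent to $\cC$;
\item[(c)] the \emph{reduction} $\bar\cT=\cT\ot\overline{\mathbb F}_p$ is a
finite tensor category.
\end{enumerate}

Two kinds of models have been studied, and neither always exists. A Hopf order
in a semisimple Hopf algebra $H$ gives a model of $\mathrm{Rep}(H)$, but Cuadra
and Meir found an $H$ of dimension $36$ with no Hopf order \cite{CM}. Etingof and
Gelaki call $p$ \emph{good} if there is a model with semisimple reduction
\cite{EG}; see \cite{GSY} for recent examples. This fails whenever $p$ is not
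coprime to the squared norm of a simple object. At such primes models have been
constructed for special families, notably for quantum $\mathfrak{sl}_2$, where
the reductions include the higher Verlinde categories \cite{BEO}. To our
knowledge the existence problem was open in general, even for $\mathrm{Rep}(H)$.
Theorem \ref{main} solves it: \emph{every fusion category has a model at every prime}.

Our first step resembles the bound behind Burciu's kernel of a character \cite[\S1]{Bu}.
There a character value is written as the trace of a canonical operator on
$M\ot W$, and it is bounded because this operator has finite order. The operator
is the $R$-matrix of the Drinfeld double, and its order is that of the twist.
In Section \ref{braids} the same finiteness, together with a Frobenius--Perron
eigenvector (cf.\ \cite[\S4]{Bu}), gives a $p$-adic bound for the trace of any
braid. This auxiliary step uses harmonic maps to buildings. Harmonic metrics were
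applied to the same local systems at archimedean places by Godfard \cite{Go}.

Section \ref{norms} turns the bound into norms on the morphisms of $\cC$. It uses
invariant theory, as do \cite{Me,Et}, and Berkovich's principle that minimal
seminorms are multiplicative.

Section \ref{covers} is the core of the paper. It produces almost projective
covers of the unit object whose length is bounded independently of the error.
The main estimate is modelled on the entropy inequalities of Han and Shearer.

In Section \ref{model} a limit of these covers is shown to split all morphisms,
by a variant of an argument from \cite{KMMZ}. The model is then built from
splitting objects, following the method of \cite{BEO,Co}.

The last section treats decomposition numbers, Hopf algebras and module
categories. It answers Questions 5.3 and 5.5 of \cite{EG}.

Fusion categories over $\mathbb C$ are defined over number fields
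\cite[Theorem 2.31]{ENO}, so we fix $p$ and work over $\Qb$. No pivotal structure
is assumed on $\cC$. We write $d(Y)$ for the Frobenius--Perron dimension of $Y$,
and $\dim Y$ for its categorical dimension in a ribbon category. Other notation
follows \cite{EGNO}.

\section{Traces of braids}\label{braids}

\sub{}\label{harm}
Let $F$ be a finite extension of $\Qp$, and $\cV$ an $F$-local system of rank $r$
on a smooth connected complex projective variety $M$. Its semisimplification has
an equivariant pluriharmonic map from the universal cover of $M$ to the building
of norms on $F^r$ \cite{GS}. Near a general point this map lies in an apartment,
with coordinates $u_1,\dots,u_r$. For $k\ge1$ the sum $\sum_i(\partial u_i)^k$
extends to a section $P_k(\cV)\in H^0(M,\mathrm{Sym}^k\Omega^1_M)$. We use the
following known facts; see \cite[\S3.3]{Ey}, \cite[Theorems A--C]{DM} and \cite{BBT}.
\begin{enumerate}
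\item[(P1)] $P_k(\cV)$ does not depend on the harmonic map, is additive in $\cV$,
and commutes with pullback.
\item[(P2)] The values of $P_1(\cV),P_2(\cV),\dots$ on a tangent vector are the
power sums of $r$ complex numbers.
\item[(P3)] If all $P_k(\cV)$ vanish, the semisimplification of $\cV$ has bounded
monodromy.
\end{enumerate}

Suppose now that $M$ is only quasi-projective, and that $\cV$ has monodromy of
finite order along every punctured disc which extends holomorphically to a
compactification. By Selberg's lemma the monodromy group is torsion free on a
finite \'etale Galois cover. There $\cV$ extends to any smooth compactification.
By (P1) the resulting $P_k$ descend to algebraic sections on $M$ which are
independent of all choices, and (P1)--(P3) still hold.

\sub{}
Let $\cB$ be a ribbon fusion category, defined over $F$. By Vafa's theorem its
twist satisfies $\theta^N=\id$ for some $N$ \cite[\S8.18]{EGNO}. Let $U_n$ be the
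space of distinct points $(z_0,\dots,z_n)$ in $\mathbb C$. The action of the pure
braid group on $\Hom(Y,X_0\ot\cdots\ot X_n)$ defines a local system on $U_n$.
The loop of a punctured disc as above is conjugate to a product of powers of
commuting full twists of groups of strands. These act with order dividing $N$,
so \ref{harm} applies. Fix $X_0$ and $k\ge1$, and let $q(Y;X_1,\dots,X_n)$ be the
regular function $P_k(\partial/\partial z_0)$ on $U_n$.

\begin{lem}\label{poly}
The function $q$ is a homogeneous polynomial of degree $k$ in the variables
$w_i=(z_0-z_i)^{-1}$, $1\le i\le n$. Moreover
\begin{align*}
q(Y;X_1,\dots,X_n)|_{w_n=w_{n-1}}&=q(Y;X_1,\dots,X_{n-1}\ot X_n),\\
q(Y;X_1,\dots,X_n)|_{w_n=0}&=q(Y\ot X_n^*;X_1,\dots,X_{n-1}).
\end{align*}
\end{lem}

\begin{proof}
For $n\ge2$ substitute $z_n=z_{n-1}+t^N$. The monodromy around $t=0$ is trivial,
so the local system extends across this divisor. Its restriction to the divisor
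is obtained by cabling the last two strands. By (P1), $q$ has no pole along
$z_n=z_{n-1}$ and the first formula holds. In the same way, the substitution
$z_n=t^{-N}$ shows that $q$ is finite at $z_n=\infty$ and gives the second formula.

The braiding permutes the indices $1,\dots,n$, so the only poles of $q$ are along
$z_0=z_i$. The connected group of maps $z\mapsto az+b$ preserves the isomorphism
class of the local system, hence $a^kq(az+b)=q(z)$. Thus $q$ is a Laurent
polynomial in the $w_i$, homogeneous of degree $k$, and it is finite along $w_i=0$.
\end{proof}

\begin{prop}\label{links}
The invariant of a framed link coloured by simple objects of $\cB$ has $p$-adic
absolute value at most $1$.
\end{prop}

\begin{proof}
Let $\rho=\FPdim(\cB)^{-1}\sum_Xd(X)X$, summed over the simple objects. Then
$\rho^2=\rho=\rho^*$. Extend $q$ multilinearly and put
$q_n=q(\rho;\rho,\dots,\rho)$. The $q_n$ are symmetric and compatible with setting
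a variable to zero. So they are given by one polynomial in the power sums of the $w_i$.

Evaluate it at $w_1,\dots,w_{n-1}$ and $a$ copies of $w_n$. The result is a
polynomial in $a$. It equals $q_n$ for all $a\ge1$ by Lemma \ref{poly}, and it
equals $q_{n-1}$ for $a=0$. Hence $q_n=q_{n-1}=\dots=q_0=0$.

By (P2), at each point $q_n$ is a sum $\sum m_j\lambda_j^k$, with $m_j>0$ and
$\lambda_j$ independent of $k$. It vanishes for all $k\ge1$, so all $\lambda_j$
are zero. Thus, for all simple labels, every $P_k$ vanishes on the curves along
which only $z_0$ moves.

Let $N_i$ be the kernel of the map forgetting the $i$-th strand of a pure braid.
Since $N_0$ is normal, it acts semisimply on each composition factor of our
representation. This action is bounded by (P3). The same holds for each $N_i$,
and $N_0N_1\cdots N_n$ is the whole pure braid group. So pure braids have integral
eigenvalues, and so does any braid $\sigma$ preserving the colours. Up to a root
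of unity, a link invariant is a sum
$\sum_Y\dim Y\cdot\mathrm{tr}(\sigma\,|\Hom(Y,X_0\ot\cdots\ot X_n))$, and the
$\dim Y$ are algebraic integers.
\end{proof}

\section{Norms on a fusion category}\label{norms}

\sub{}
Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Let $K$ be the metric
ultrapower of $\mathbb C_p$, that is, bounded sequences modulo those with
$\lim_\omega|x_j|=0$. In this section and the next, $O$ is its valuation ring and
scalars are extended to $K$.

The field $K$ is algebraically closed and spherically complete, and
$|K^\times|=\mathbb R_{>0}$. Norms are always ultrametric. So a finite dimensional
normed space $V$ has an orthonormal basis, and linear maps and pairings have
singular values $\sigma_1\ge\sigma_2\ge\cdots$. The unit ball is denoted by
$V^\circ$, and the \emph{length} of $\bigoplus O/(a_i)$ is $-\sum\log_p|a_i|$.
By a diagonal argument, countably many inequalities $|f_i|\le1$ have a common
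solution on a closed subvariety of $K^n$, inside $O^n$, as soon as any finitely
many of them do.

\begin{lem}\label{git}
Let $G=\prod_iGL_{r_i}$, and consider a countable family of mixed tensors $T$ in
the spaces $K^{r_i}$. Let $A\subset K[G]$ be the algebra generated by the
coordinates of the $gT$. Suppose that:
\begin{enumerate}
\item all complete contractions of tensor products of the $T$ lie in $O$;
\item $A$ is finitely generated and $G\to\mathrm{Spec}\,A$ is surjective.
\end{enumerate}
Then for some $g\in G(K)$ all the $gT$ have coordinates in $O$.
\end{lem}

\begin{proof}
Let $\int$ be the invariant functional on $K[G]$ with $\int1=1$. We first bound it
on a monomial of degree at most $m$ in the entries of $g,g^{-1}\in GL_r$. Its value
there is rational and is the Haar integral over $U(r)$.

In Hurwitz's parametrization, a Haar unitary matrix is a product of a phase and
$r(r-1)/2$ blocks
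$\left(\begin{smallmatrix}a&b\\-\bar b&\bar a\end{smallmatrix}\right)$, all
independent. The arguments of $a,b$ are uniform, and $|b|^2$ has density
$kt^{k-1}$ for some $k<r$. The nonzero moments of a block are the numbers
$k\int_0^1t^{j+k-1}(1-t)^i\,dt$. Those which occur are integer combinations of
the $1/l$ with $l\le m+r$. So the integral of the monomial has $p$-adic absolute
value at most $(m+r)^{r^2}$.

Let $R_m$ be the $O$-span of the products of coordinates of tensors $gT$ having at
most $m$ legs in total. Such a product is $\langle e,gT'\rangle$, where $e$ is a
basis tensor and $T'$ is a tensor product of the $T$. Its integral is
$\langle e^\natural,T'\rangle$, where $e^\natural$ is the projection of $e$ to the
invariants. The coordinates of $e^\natural$ are bounded by a polynomial in $m$.
The invariant tensors with integer coordinates are spanned over $\mathbb Z$ by the
complete contractions \cite{DP}. By (1), $|\int f|$ is therefore bounded on $R_m$
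by a polynomial in $m$.

If $1/p\in R_m$, then $p^{-j}\in R_{mj}$ for all $j$, which contradicts this bound.
So $p$ is not invertible in $R=\bigcup R_m$. Any finitely generated $O$-subalgebra
of $R$ then has a homomorphism to $O$, by the Nullstellensatz for affinoid algebras
\cite[6.1.2]{BGR} applied to its $p$-adic completion. Hence $A$ has a $K$-point
which is integral on $R$. By (2) it comes from some $g$.
\end{proof}

\sub{}\label{setup}
Let $\cR$ be a ribbon fusion category with braiding $c$, and $\Phi:\cR\to\cC$ a
surjective central tensor functor. Every fusion category $\cC$ admits one: take
for $\cR$ the sphericalization \cite[Remark 3.1, Proposition 5.14]{ENO} of its
Drinfeld center. If $\cC$ is braided, we take the sphericalization of $\cC$ itself.

Let $\cA$ be the category whose objects are finite direct sums of words in the
simple objects of $\cR$ and their duals, with
$\Hom(Y,Y')=\Hom_\cC(\Phi Y,\Phi Y')$. Its idempotent completion is $\cC$.
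Coloured tangles define morphisms of $\cA$. Since $\Phi$ is central,
\begin{equation}\label{slide}
c_{Y,Y'}\circ(\id_Y\ot x)=x\ot\id_Y\qquad\text{for all }x\in\Hom(\one,Y').
\end{equation}

An \emph{admissible norm} is a family of seminorms on the $\Hom$ spaces of $\cA$,
submultiplicative for $\circ$ and $\ot$, such that $\|\id_\one\|=1$ and all
matrices of tangles have norm at most $1$. The duality isomorphisms between $\Hom$
spaces are then isometries. The seminorms are norms, because the composition
pairing $\Hom(Y,\one)\times\Hom(\one,Y)\to K$ is nondegenerate. By Zorn's lemma
every admissible norm dominates a minimal one.

\begin{prop}\label{exist}
If $\cR=\cC$ is modular and $\Phi=\id$, an admissible norm exists.
\end{prop}

\begin{proof}
Let $X_a$ be the simple objects and $D=\sum(\dim X_a)^2$. Let $\pi_Y$ be the
projection of $Y$ onto its $\one$-isotypic part. By \cite[\S3.1]{BK},
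\begin{equation}\label{kirby}
D\pi_Y=\sum_a\dim X_a\cdot(\text{a loop coloured $X_a$ around }Y).
\end{equation}
Let $G$ be the product of the groups $GL(\Hom(X_e,X_a\ot X_b))$ with
$X_a,X_b\ne\one$. An element $g\in G$ determines bases $x_i(g)$ of these spaces
and dual bases $y_i(g)$ of the spaces $\Hom(X_a\ot X_b,X_e)$. A \emph{diagram} is a
morphism built from tangles and the vertices $Dx_i(g)$, $Dy_i(g)$. The values of a
closed diagram, for all choices of the indices $i$, are the coordinates of a tensor
$gT$. We check the hypotheses of Lemma \ref{git}.

In a complete contraction, bring each pair of matched vertices together by an
isotopy. The sum over $i$ replaces the pair by $D^2\dim X_e\cdot\pi_Y$, with
$Y=X_a\ot X_b\ot X_e^*$. So (1) follows from \eqref{kirby} and Proposition \ref{links}.

Closed diagrams are invariant under the central torus $G_0$ of scalars
$\lambda_a\lambda_b\lambda_e^{-1}$. The structure constants of $\cC$ in the bases
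$x_i(g)$ are multiples of closed diagrams. Thus
$A_0\subset A\subset K[G/G_0]$, where $A_0$ is generated by the structure constants.
By Ocneanu rigidity their orbit is closed, with finite stabilizer in $G/G_0$
(\cite[Theorems 2.28, 2.31]{ENO}; see also \cite[\S4.1]{Et}). So $K[G/G_0]$ is
finite over $A_0$, which gives (2).

Choose $g$ such that all closed diagrams lie in $O$. Diagrams span all $\Hom$
spaces over $K$, and their $O$-spans define an admissible norm.
\end{proof}

\begin{prop}\label{isom}
For a minimal admissible norm, the maps
$\Hom(\one,Y)\ot\Hom(\one,Y')\to\Hom(\one,Y\ot Y')$ are isometric embeddings.
\end{prop}

\begin{proof}
Otherwise there are orthonormal families $x_1,\dots,x_r$ and $x'_1,\dots,x'_r$,
and $t\in K^\times$ with $|t|<1$, such that $z=\sum x_i\ot x'_i$ has norm at most
$|t|^2$. For $y$ in an $O$-basis of $\Hom(Y^{\ot k}\ot Y'^{\ot l},\one)^\circ$
consider the mixed tensor for $GL_r$ with coordinates
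\[
t^{-k-l}\,y\circ(x_{i_1}\ot\cdots\ot x_{i_k}\ot x'_{j_1}\ot\cdots\ot x'_{j_l}).
\]
By \eqref{slide}, a complete contraction of a product of these has the form
$y'\circ(t^{-2}z)^{\ot n}$ with $\|y'\|\le1$. The tensors with $k+l=1$ show that
$A=K[GL_r]$. Let $g$ be given by Lemma \ref{git}. Let $S$ consist of the vectors
$t^{-1}\sum_jg_{ij}x_j$ and $t^{-1}\sum_j(g^{-1})_{ji}x'_j$.

Consider the $O$-spans of the morphisms $f\circ(s_1\ot\cdots\ot s_n\ot\id)$, with
$\|f\|\le1$ and $s_i\in S$. By \eqref{slide} they are closed under $\circ$ and
$\ot$, and by the choice of $g$ they meet $\End(\one)$ in $O$. So they define an
admissible norm dominated by the given one. By minimality the elements of $S$ have
norm at most $1$. Then $t^{-1}g$ and $t^{-1}g^{-1}$ are both integral matrices,
which is impossible.
\end{proof}

\begin{thm}\label{norm}
For any $\Phi$ as in \ref{setup} there is an admissible norm such that:
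\begin{enumerate}
\item[(N1)] the maps in Proposition \ref{isom}, and hence their analogues for
$\Hom(-,\one)$, are isometric embeddings;
\item[(N2)] the singular values of the pairings
$\Hom(Y,\one)\times\Hom(\one,Y)\to K$, over all $Y$, have infimum $\beta>0$.
\end{enumerate}
\end{thm}

\begin{proof}
Take a minimal admissible norm for the modular category $\mathcal Z(\cR)$, and
restrict it to the full subcategory $\cR$. Write $\pi_Y=\sum x_iy_i$, with $x_i$
an orthonormal basis and $y_i$ its dual basis. Proposition \ref{isom} and
\eqref{kirby} give $\max\|y_i\|=\|\pi_Y\|\le|D|^{-1}$. So (N2) holds in $\cR$.

There is a connected \'etale algebra $L=\one\oplus L'$ in $\cR$ for which $\Phi$ is
the free module functor \cite[Lemma 3.5]{DMNO}. Thus
$\Hom_\cA(Y,Y')=\Hom_\cR(Y,Y'\ot L)$. After rescaling $L'$, the multiplication of
$L$ has norm at most $1$. The norms of the spaces on the right then form an
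admissible norm on $\cA$.

The form $L\ot L\to L\to\one$ is nondegenerate. It identifies $\Hom_\cR(Y,L)$ with
$\Hom_\cR(Y\ot L,\one)$, with distortion bounded independently of $Y$, and this
identifies the two composition pairings. So (N2) holds in $\cA$. It still holds for
any smaller admissible norm, and a minimal one also satisfies (N1).
\end{proof}

\section{Covers of the unit object}\label{covers}

Fix a norm as in Theorem \ref{norm}. A \emph{cover} is a morphism $g:Y\to\one$ of
norm $1$. Let $Z\in\cA$ be the direct sum of $\one$, the simple objects of $\cR$
and their duals, and put $d=d(Z)$. We write $Z^n$ for $Z^{\ot n}$. Every object of
$\cA$ is an orthogonal direct summand of some $Z^n$. Since $Z$ contains all simple
objects of $\cC$, the Frobenius--Perron theorem gives
\begin{equation}\label{growth}
\dim_K\Hom(Z^n,Y)\sim d^n\,d(Y)/\FPdim(\cC).
\end{equation}

A cover $u$ is \emph{$\epsilon$-projective} if for every cover $g$ one has $u=gh$
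with $\|h\|\le1+\epsilon$.

\begin{lem}\label{almost}
There is an $\epsilon$-projective cover for every $\epsilon>0$.
\end{lem}

\begin{proof}
Choose $Q$ and orthonormal bases $x_i$ of $\Hom(\one,Q)$ and $y_i$ of
$\Hom(Q,\one)$, with $y_ix_j=0$ for $i\ne j$ and $|y_1x_1|\le(1+\epsilon)\beta$.
Let $g:Y\to\one$ be a cover and $v:\one\to Y^*$ its dual. The vectors $v\ot x_i$
are orthonormal by (N1). By (N2) some morphism $Y^*\ot Q\to\one$ of norm at most
$1+\epsilon$ sends $v\ot x_i$ to $y_1x_i$ for all $i$. The corresponding
$h:Q\to Y$ satisfies $gh=y_1$.
\end{proof}

This argument gives no control on the size of $Q$ as $\epsilon\to0$. The rest of
the section obtains such control.

\sub{}
Let $v:\one\to V$ have norm $1$. Let $\iota_i:V^{n-1}\to V^n$ insert $v$ in position
$i$. For $S\subset\{1,\dots,n\}$, let $\iota_S:V^{|S|}\to V^n$ insert $v$ in all
positions outside $S$.

\begin{lem}\label{retr}
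There is $p_S:V^n\to V^{|S|}$ with $\|p_S\|\le\beta^{-1}$, such that
$p_S\iota_i=0$ for $i\in S$, and $p_S\iota_S-\id$ is a sum of morphisms which
factor through insertions $\iota_j$.
\end{lem}

\begin{proof}
We treat the factors from left to right. Before step $i$ the object is
$V^{i-1}\ot V^j\ot V\ot V^{n-i}$, where $j=|S\cap\{1,\dots,i-1\}|$. Call the first
three blocks auxiliary, kept and current. Let $r_i$ apply $c_{V^j,V}$, so that the
current factor becomes the last auxiliary one.

If $i\notin S$, apply $r_i$. If $i\in S$, apply $a_i-b_i$. Here $a_i$ inserts $v$ as
the last auxiliary factor and keeps the current one, while $b_i$ applies $r_i$ and
then inserts $v$ as the last kept factor. At the end, apply to the auxiliary block a
morphism $y:V^n\to\one$ with $y\circ v^{\ot n}=1$ and $\|y\|\le\beta^{-1}$. It
exists by (N1) and (N2). This defines $p_S$.

If the current factor is $v$, then by \eqref{slide} the map $r_i$ just deletes it
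and inserts $v$ in the auxiliary block. So $a_i$ and $b_i$ agree in this case, and
$p_S\iota_i=0$ for $i\in S$. Now expand $p_S\iota_S$. The term with no $b_i$ is the
identity. In any other term the last $b_i$ inserts $v$ as a kept factor, and the
later steps do not affect this factor.
\end{proof}

\begin{prop}\label{onto}
Let $g:Y\to\one$ be a cover. Then the length of the cokernel of
$\Hom(Z^n,Y)^\circ\to\Hom(Z^n,\one)^\circ$, divided by $d^n$, tends to $0$ in
Ces\`aro mean.
\end{prop}

\begin{proof}
Embed $Y^*$ as an orthogonal summand of $V=Z^k$, and let $v:\one\to V$ be the dual
of $g$. It suffices to treat the objects $V^n\ot W$, for each $W=Z^r$ with $r<k$.

Let $H(X)$ be the dual of the normed space $\Hom(X,\one)$. Put $E_n=H(V^n\ot W)$ and
$e_n=\dim E_n$. Let $\ell_n$ be the length of the cokernel for $V^n\ot W$. By
transposition, $\ell_{n-1}$ is the colength of $\iota_1(E_{n-1}^\circ)$ in the unit
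ball of the subspace $\iota_1(E_{n-1})$ of $E_n$. By \eqref{slide} the same holds
for every $\iota_i$.

Write $V=v(\one)\oplus C$ in $\cC$. Then $E_n=\bigoplus_SE_S$, where $S$ is the set
of positions occupied by $C$, and $E_S\cong H(C^{|S|}\ot W)$. Give $H(C^j\ot W)$ the
quotient norm of $E_j/\sum_i\iota_i(E_{j-1})$. For a family $\cD$ of subsets put
$E_\cD=\bigoplus_{S\in\cD}E_S$. Let $\vol(\cD)$ be the signed length of the lattice
$E_n^\circ\cap E_\cD$ relative to $\bigoplus_{S\in\cD}E_S^\circ$. The lattice for
$\cD\cup\cD'$ contains the sum of those for $\cD$ and $\cD'$, so
\begin{equation}\label{super}
\vol(\cD)+\vol(\cD')\le\vol(\cD\cup\cD')+\vol(\cD\cap\cD').
\end{equation}

Suppose $\cD$ is closed under taking subsets, and let $S$ be maximal in $\cD$. The
projection of $E_n^\circ\cap E_\cD$ to $E_S$ contains $E_S^\circ$, since
$\|\iota_S\|\le1$. Every other member of $\cD$ omits some $i\in S$, so this
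projection is induced by $p_S$ and has norm at most $\beta^{-1}$. Put
$s=-\log_p\beta$. For families $\cD'\subset\cD$ closed under taking subsets, we get
\[
0\le\vol(\cD)-\vol(\cD')\le s(\dim E_\cD-\dim E_{\cD'}).
\]
Let $b_n$ be the volume of the family of all subsets. Then $0\le b_n\le se_n$. If
$\dim E_\cD=\alpha e_n$, then also
\begin{equation}\label{linear}
\vol(\cD)-\alpha b_n=(1-\alpha)\vol(\cD)-\alpha(b_n-\vol(\cD))
\le s\alpha(1-\alpha)e_n .
\end{equation}

Each of the $n$ families $\{S:i\notin S\}$ has volume $b_{n-1}+\ell_{n-1}$.
Repeated use of \eqref{super} replaces them by the chain of families
$\{S:n-|S|\ge j\}$, $1\le j\le n$, without decreasing the total volume.

Choose $S$ at random with probability $\dim E_S/e_n$. Put $\xi=n-|S|$ and
$\alpha_j=\Pr(\xi\ge j)$. Then
\[
\sum_j\alpha_j=\mathbb E\xi=ne_{n-1}/e_n,\qquad
\mathbb E\,\xi(\xi-1)=n(n-1)e_{n-2}/e_n .
\]
By \eqref{growth} the variance of $\xi$ is $o(n^2)$. If $\xi'$ is an independent
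copy, then $\sum_j\alpha_j(1-\alpha_j)=\frac12\mathbb E|\xi-\xi'|=o(n)$. Now
\eqref{linear} gives
$n(b_{n-1}+\ell_{n-1})\le ne_{n-1}b_n/e_n+o(n)e_n$, that is,
\[
\frac{\ell_{n-1}}{e_{n-1}}\le\frac{b_n}{e_n}-\frac{b_{n-1}}{e_{n-1}}+o(1).
\]
The differences telescope and $b_n/e_n$ is bounded.
\end{proof}

\sub{}
Let $K'$ be the metric ultrapower of $K$, with valuation ring $O'$ and residue field
$k'$. Define a $k'$-linear monoidal category $\cU$ as follows. Its objects are
arbitrary sequences of objects of $\cA$. Its morphisms are sequences $(f_j)$ with
$\|f_j\|\le1$, modulo those with $\lim_\omega\|f_j\|<1$. Objects of $\cA$ are viewed
as constant sequences. By (N1) the maps
$\Hom_\cU(Y,\one)\ot\Hom_\cU(Y',\one)\to\Hom_\cU(Y\ot Y',\one)$ are injective.

Fix a positive linear functional $\mathrm{Lim}$ on bounded sequences which extends
the Ces\`aro limit. For $\eta>0$ let $p^\eta$ denote an element of $K$ of absolute
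value $p^{-\eta}$. Let $a=(a_j):A\to X$ be a morphism of $\cU$ with $X=Z$ or
$X=\one$. To the map $\Hom(Z^n,A_j)^\circ\to\Hom(Z^n,X)^\circ$ attach two numbers:
\begin{itemize}
\item $\eta^{-1}$ times the length of its image modulo $p^\eta$;
\item the number of its singular values greater than $p^{-\eta}$.
\end{itemize}
Divide both by $\dim\Hom(Z^n,\one)$, apply $\mathrm{Lim}$ in $n$ and then
$\lim_\omega$ in $j$. Call the results $\lambda(a,\eta)$ and $\nu(a,\eta)$. For
$\eta'<\eta$ one has
$(1-\eta'/\eta)\nu(a,\eta')\le\lambda(a,\eta)\le\nu(a,\eta)$. So both decrease to
the same limit $\rk a$ as $\eta\to0$.

The description by $\lambda$ shows that $\rk a$ is independent of the representative
and that $\rk(af)\le\rk a$. By \eqref{growth}, $\rk\id_Z=d$. By Proposition
\ref{onto}, $\lambda(g,\eta)=1$ for every nonzero $g:A\to\one$.

\begin{lem}\label{dich}
Let $a:A\to Z$ and $0\ne g:A\to\one$ be morphisms of $\cU$. Suppose that $ah=0$
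implies $gh=0$. Then $\rk a\ge\rk(af)+1$ whenever $gf=0$.
\end{lem}

\begin{proof}
Fix $\eta>0$. Let $m_j$ be the supremum of $\|g_jh\|$ over all $h$ with $\|h\|\le1$
and $\|a_jh\|\le p^{-\eta}$. Applying the hypothesis to nearly extremal $h_j$ gives
$\lim_\omega m_j<1$. Choose $0<\eta'<\eta$ such that $m_j$ and $\|g_jf_j\|$ are at
most $p^{-\eta'}$ for $\omega$-almost all $j$.

Split $\Hom(Z^n,A_j)^\circ=M_0\oplus M_1$, where $M_0$ accounts for the singular
values of $a_j$ greater than $p^{-\eta}$. Modulo $p^{\eta'}$ the pair $(a_j,g_j)$
kills $M_1$, so its image has length at most $\eta'\,\mathrm{rank}\,M_0$. This length
is at least the sum of the lengths of the images of $g_j$ and $a_jf_j$. Hence
$\nu(a,\eta)\ge\lambda(g,\eta')+\lambda(af,\eta')\ge1+\rk(af)$. Let $\eta\to0$.
\end{proof}

\begin{lem}\label{core}
Let $0\ne g:Y\to\one$ and $\psi_1,\dots,\psi_m:Y\to Z$ be morphisms of $\cU$, with
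$m>d$. There are a nontrivial linear combination $\psi$ of the $\psi_i$ and a
morphism $h$ such that $\psi h=0$ and $gh\ne0$.
\end{lem}

\begin{proof}
For morphisms with target $Z$ write $b\le a$ if $b$ factors through $a$. For
$f:A\to\one$ put $\kappa_f=\id\ot f-f\ot\id:A\ot A\to A$, so that $f\kappa_f=0$.
Call a pair $b\le a$ a \emph{step} if $\rk a\ge\rk b+1$ and $a\kappa_f\le b$ for some
nonzero $f$. Choose a chain
\[
0=a_0\le b_1\le a_1\le\dots\le b_r\le a_r\le b_{r+1}=\id_Z
\]
with the largest possible number of steps $b_i\le a_i$. Then $r\le d$. To
\emph{refine} will mean to compose $g$ and all $\psi_i$ with some $h$ such that
$gh\ne0$.

\emph{If $\psi\le b_{i+1}$, then $\psi\le a_i$ after refining.} Put
$a=(\psi,a_i):Y\oplus A_i\to Z$ and $f=(g,0)$. If $ah=0$ and $fh\ne0$ for some $h$,
refine by the first component of $h$. Otherwise put $b=(a\kappa_f,a_i)$. Then
$a_i\le b\le a\le b_{i+1}$, and $b\le a$ is a step by Lemma \ref{dich}. This
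contradicts the choice of the chain.

\emph{If $\psi\le a_i$ on a space of linear combinations and $i\ge1$, then after
refining $\psi\le b_i$ on a subspace of codimension at most $1$.} Write
$\psi=a_i\alpha_\psi$ with $\alpha_\psi$ linear in the coefficients, and take
$f\ne0$ with $a_i\kappa_f\le b_i$. If $g'=f\alpha_\psi$ is not a multiple of $g$,
refine by $\kappa_{g'}$. This kills $g'$, and it is allowed because
$g\kappa_{g'}=g\ot g'-g'\ot g\ne0$. After doing so for a basis, all $f\alpha_\psi$
are multiples of $g$. So $f\alpha_\psi=0$ on a subspace of codimension at most $1$.
There $\alpha_\psi\circ(\id\ot f)=\kappa_f\circ(\alpha_\psi\ot\id)$, and it remains
to refine by $\id\ot f$.

Descending the chain, we reach $\psi\le a_0=0$ on a subspace of codimension at most
$r<m$.
\end{proof}

\begin{thm}\label{bounded}
There is a constant $M$ with the following property. For every $\epsilon>0$ there
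are an $\epsilon$-projective cover $u:Q\to\one$ and an idempotent $e\in\End(Q)$ such
that $ue=u$, $\|e\|\le(1+\epsilon)^{2M}$, and the image of $e$ has length at most
$M$ in $\cC$.
\end{thm}

\begin{proof}
Take $u$ from Lemma \ref{almost}, put $m=\lfloor d\rfloor+1$, and fix $0<\tau<1$.
For $h:Y\to Q$ with $\|h\|\le1$, let $\sigma_i(h)$ be the singular values of
$\phi\mapsto\phi h$ on $\Hom(Q,Z)$. The norm
$N_h(\phi)=\max(\|\phi h\|,\tau\|\phi\|)$ has determinant
$\Delta(h)=\prod_i\max(\sigma_i(h),\tau)$ relative to the given one. Let
$\Delta_0>0$ be the limit, as $\delta\to0$, of
$\inf\{\Delta(h):\|uh\|\ge1-\delta\}$. Choose $h_j$ with $\|uh_j\|\to1$ and
$\Delta(h_j)\to\Delta_0$.

We claim that $\lim_\omega\sigma_m(h_j)\le\tau$. Suppose not. Choose
$\phi_{1j},\dots,\phi_{mj}$ of norm at most $\sigma_m(h_j)^{-1}$ such that the
$\phi_{ij}h_j$ are orthonormal. Apply Lemma \ref{core} to these and to $(uh_j)$. It
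gives $h'_j$ of norm at most $1$ and combinations $\phi_j$ with
\[
\lim_\omega\|uh_jh'_j\|=1,\qquad \lim_\omega N_{h_j}(\phi_j)=1,\qquad
\lim_\omega N_{h_jh'_j}(\phi_j)<1 .
\]
As $N_{h_jh'_j}\le N_{h_j}$, we get $\lim_\omega\Delta(h_jh'_j)<\Delta_0$, a
contradiction.

So there is $h$ with $\|uh\|\ge(1+\epsilon)^{-1}$ and $\sigma_m(h)\le2\tau$. Since
$u$ is $\epsilon$-projective, $u=ut$ for some $t=hh'$ with
$\|h'\|\le(1+\epsilon)^2$.

The algebra $\End(Q)$ is a fixed product of matrix algebras, and it acts faithfully
on $\Hom(Q,Z)$. The $m$-th singular value of $t$ on this space tends to $0$ with
$\tau$. Hence so does the distance from $t$ to some $t_0$ whose matrix blocks all
have rank less than $m$. Fix $x:\one\to Q$ with $ux=1$, and put
$t_1=t_0+x(u-ut_0)$. For small $\tau$ we have $ut_1=u$ and
$\|t_1\|\le(1+\epsilon)^2$. The image of $t_1$ has length at most
$M=m\cdot\mathrm{rank}(\cC)$.

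Thus $t_1$ is killed by a polynomial $f_0f_1$ of degree at most $M+1$, where $f_0$ is
monic with roots of absolute value less than $1$ and $f_0(0)=0$, and
$f_1(z)=\prod(1-z/\lambda)$ with all $|\lambda|\ge1$. The polynomial $f_1$ is
invertible in the local ring $O[z]/(f_0)$. Let $f_2$ be its inverse, with
$\deg f_2<\deg f_0$. Then $1-f_1f_2\in O[z]$ has degree at most $M$ and vanishes at
$0$. Its value $e$ at $t_1$ is the spectral projection for the eigenvalues with
$|\lambda|\ge1$, and has the required properties.
\end{proof}

\section{Construction of the model}\label{model}

\sub{}\label{limit}
Consider sequences $(Y_j,e_j)$, where $e_j\in\End(Y_j)$ are idempotents with images
of bounded length and $\lim_\omega\|e_j\|\le1$. As morphisms take the metric
ultraproduct of the spaces $e'_j\Hom(Y_j,Y'_j)e_j$. Its dimension over $K'$ is the
limit of their dimensions. We obtain a normed rigid monoidal category which contains
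$\cA\ot K'$ as a full subcategory, and which satisfies (N1) and (N2).

Its idempotent completion is $\cC\ot K'$. Indeed, let $m_X$ be the limiting
multiplicity of a simple object $X$ in a sequence $Y$. By (N2) and duality every
nonzero morphism $X\to Y$ splits, so $\bigoplus X^{\oplus m_X}$ is a summand of $Y$.
The complement is zero, since $\dim\End(Y)=\sum m_X^2$.

Let $\cE$ be the idempotent completion of the subcategory of morphisms of norm at
most $1$, and let $\bar\cE=\cE\ot_{O'}k'$. The $\Hom$ modules of $\cE$ are free of
finite rank and idempotents lift. So both categories are Krull--Schmidt, with the
same indecomposable objects, and dimensions of $\Hom$ spaces in $\bar\cE$ can be
computed in $\cC$. By (N1), a tensor product of nonzero morphisms to $\one$ is
nonzero in $\bar\cE$.

Apply Theorem \ref{bounded} with $\epsilon=1/j$. It gives a nonzero morphism
$u:Q\to\one$ of $\bar\cE$ which \emph{factors through every nonzero morphism to
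$\one$}. Restricting $u$ to a summand, we may assume that $Q$ is indecomposable.

A morphism of $\bar\cE$ is \emph{split} if it is a direct sum of an isomorphism and
a zero morphism.

\begin{lem}\label{mult}
In $\bar\cE$ the following hold.
\begin{enumerate}
\item If $0\ne g:Y\to\one$, then $\id_Q\ot g$ and $g\ot\id_Q$ have sections.
\item If $\id_P\ot u$ or $u\ot\id_P$ has a section, then the multiplicity of $Q$ in
$P$ is $\dim\Hom(P,\one)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $u=(u\ot u)\delta$. The endomorphism $t=(\id\ot u)\delta$ of $Q$ satisfies
$ut=u$. It is not nilpotent, so it is invertible. Hence $\id_Q\ot u$ has a section,
and it factors through $\id_Q\ot g$. The other side is symmetric.

(2) We may assume $P$ indecomposable, and that $\id_P\ot u$ has a section $s$. Any
$f:P\to\one$ equals $u(f\ot\id)s$, so it factors through $u$. If $f\ne0$, then $u$
also factors through $f$, and as in (1) we get $P\cong Q$. For $P=Q$ this shows that
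$\Hom(Q,\one)$ is a simple module over the local algebra $\End(Q)$. So it has
dimension $1$.
\end{proof}

\begin{prop}\label{split}
For every morphism $f$ of $\bar\cE$, both $\id_Q\ot f$ and $f\ot\id_Q$ are split.
\end{prop}

\begin{proof}
Every morphism is isomorphic to $\id_X\oplus f'$ with $f'$ in the radical, and $X$
is unique up to isomorphism. Let $\mathrm{sp}$ assign to the morphism the number
$d(X)$. This function is additive.

Suppose $\id_Q\ot f$ has radical part $0\ne f':Y_1\to Y_2$. Apply Lemma
\ref{mult}(1) to the corresponding morphism $Y_2^*\ot Y_1\to\one$. It shows that
$\id_Q$ factors through $\id_{Q\ot Y_2^*}\ot f'$. Put $W=Z\oplus(Q\ot Y_2^*)$. Then
\begin{equation}\label{subh}
\mathrm{sp}(\id_{W\ot P}\ot f)\ge d(W)\,\mathrm{sp}(\id_P\ot f)
\end{equation}
for all $P$, with strict inequality for $P=Q$.

Consider the Markov chain on the indecomposable summands of the objects
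$W^{\ot n}\ot Q$, in which $P$ moves to $P'$ with probability
$[W\ot P:P']\,d(P')/d(W\ot P)$. By Lemma \ref{mult},
\[
[W\ot P:Q]=\dim\Hom(W\ot P,\one)\ge d(P)/d,
\]
because $Z$ contains every simple object of $\cC$. So the probability of moving to
$Q$ is bounded below, uniformly in $P$. Hence there is a stationary probability
distribution, and it gives positive mass to $Q$. By \eqref{subh}, one step of the
chain strictly increases the mean of the bounded function
$\mathrm{sp}(\id_P\ot f)/d(P)$. This contradicts stationarity. The other side is
symmetric.
\end{proof}

Let $\cP\subset\cE$ consist of the objects $P$ for which $\id_P\ot f$ and
$f\ot\id_P$ are split for all $f$ in $\bar\cE$. It contains $Q$. It is closed under
sums, summands, duals and tensoring on either side with any object.

\begin{lem}\label{finite}
For $P\in\cP$ the morphism $\id_P\ot u$ of $\bar\cE$ has a section. Every
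indecomposable object of $\cP$ is a summand of $Z\ot Q$.
\end{lem}

\begin{proof}
The morphism $\id_P\ot u$ is split. Its cokernel $q$ satisfies $q\ot u=0$, so $q=0$
by (N1). Let $s$ be a section.

Let $P$ be indecomposable. There is a nonzero $f:P\to Z$, since there is one in
$\cC$. Put $f_Q=f\ot\id_Q$ and choose $h$ with $f_Qhf_Q=f_Q$. Then
$t=(\id_P\ot u)hf_Qs$ satisfies $ft=f$. So $t$ is invertible, and it factors through
$Z\ot Q$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Every fusion category $\cC$ over $\Qb$ has a model over the ring of integers of a
finite extension of $\Qp$. If $\cC$ is braided, the model can be chosen braided.
\end{thm}

\begin{proof}
We first work over $O'$. Let $P$ be the sum of the finitely many indecomposable
objects of $\cP$, and $E=\End_\cE(P)$. Let $\cT$ be the category of finitely
presented $E$-modules, viewed as contravariant functors on $\cP$. Its projective
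objects form $\cP$. Extend the tensor product of $\cP$ to $\cT$ by right exactness.

For $P_1,P_2\in\cP$ and $X\in\cT$, the value of $X\ot P_1$ at $P_2$ is the value of
$X$ at $P_2\ot{}^*P_1$. Indeed, both are right exact in $X$ and they agree on $\cP$.
A similar formula holds for $P_1\ot X$. So tensoring with a projective object is
exact, and $\Hom_\cE(-,\one)$ is a unit object. The functor $Y\mapsto\Hom_\cE(-,Y)$
is then monoidal on $\cP\cup\{\one\}$, which gives (a). Since $Z\ot Q$ contains all
simple objects of $\cC$, \ref{limit} gives $\cT\ot K'\simeq\cC\ot K'$.

Consider $\bar\cT=\cT\ot k'$. Its unit is a one-dimensional quotient of $Q$, by
Lemmas \ref{mult} and \ref{finite}. Hence the exact functor $Q\ot-$ is faithful. Any
object $X$ is the cokernel of a morphism $f$ between projective objects, so $Q\ot X$
is projective by Proposition \ref{split}. Thus $Q\ot X\ot-$ is exact, and therefore
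$X\ot-$ is exact. Similarly $-\ot X$ is exact. When the tensor product is exact, the
cokernel of a morphism $f$ between rigid objects is rigid, its duals being the
kernels of the duals of $f$. So $\bar\cT$ is a finite tensor category.

It remains to descend. The model is given by finitely many structure constants in
$O'$. These describe $E$, the bimodule $\Hom(P,P\ot P)$, the unit, the associativity
and unit constraints, and the duals of $P$. The equivalence with $\cC\ot K'$ is given
by finitely many elements of $K'$. The axioms are polynomial identities. As just
shown, (c) follows once the unit has rank one and $P\ot X$, $X\ot P$ are projective
for every module $X$ over the residue algebra. By exactness it is enough to test
simple $X$, and these have dimension at most the rank of $E$.

So the existence of a model with the given ranks is a first order statement about a
valued field, with parameters in $\Qb$. The theory of algebraically closed
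nontrivially valued fields is model complete \cite{Ro}. The statement holds in $K'$,
hence in $\Qb$, and the constants then lie in a finite extension of $\Qp$.

If $\cC$ is braided, then $\Phi$ was chosen braided. The braiding of $\cA$ and its
inverse have norm at most $1$, so they pass to $\cE$ and $\cT$. We include them among
the structure constants.
\end{proof}

\section{Some applications}\label{appl}

In this section $\cT$ is any model of $\cC$, over a ring of integers $O$ with
uniformizer $\varpi$. We enlarge $O$ whenever necessary. A \emph{lattice} is an
object of $\cT$ which is free over $O$. For simple objects $X\in\cC$ and
$S\in\bar\cT$, let $[X:S]$ be the multiplicity of $S$ in the reduction of a lattice
in $X$. As for any order in a split semisimple algebra, $[X:S]$ is also the
multiplicity of $X$ in the projective cover $P_S\in\cT$ of $S$.

\begin{prop}\label{brauer}
The map $X\mapsto\sum_S[X:S]S$ is a homomorphism of Grothendieck rings which preserves
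Frobenius--Perron dimensions. Moreover $\FPdim(\bar\cT)=\FPdim(\cC)$, and $\bar\cT$ is
integral if $\cC$ is.
\end{prop}

\begin{proof}
If $\Lambda$ is a lattice and $P$ is projective, then $P\ot\Lambda$ is a lattice with
projective reduction, so it is projective. As in Theorem \ref{main}, $\Lambda\ot-$ is
exact. So lattices are closed under tensor products, and the map is multiplicative.
It preserves $d$, which is the only positive character. Then
\[
\sum_Sd(S)d(P_S)=\sum_{S,X}d(S)[X:S]d(X)=\sum_Xd(X)^2 .
\]
Each $d(S)$ bounds the absolute values of its Galois conjugates. Hence if
$d(X)=\sum_S[X:S]d(S)$ is an integer, so is every $d(S)$ which occurs.
\end{proof}

The obstruction found in \cite{CM} therefore disappears after a quasi-Hopf twist.

\begin{cor}
Let $H$ be a semisimple Hopf algebra over $\Qb$. Some twist of $H$, as a
quasi-bialgebra, has an order over the ring of integers of a finite extension of $\Qp$.
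\end{cor}

\begin{proof}
Take a model of $\mathrm{Rep}(H)$, and put $P=\bigoplus P_S^{\oplus d(S)}$ and
$E=\End(P)$. Then each $X\in\bar\cT$ is an $E$-module of dimension $d(X)$. The tensor
product is given by the bimodule $B=\Hom(P,P\ot P)$. It is exact on $\bar\cT$ and
multiplies dimensions, so the reduction of $B$ is free of rank one over that of
$E\ot E$. Hence $B\cong E\ot E$. This gives a comultiplication $E\to E\ot E$ and an
invertible associator in $E^{\ot3}$. Over $\Qb$ any two quasi-fiber functors differ by
a twist \cite[\S5.14]{EGNO}.
\end{proof}

\begin{thm}\label{modules}
Let $A\in\cC$ be an algebra whose category of modules is semisimple. After enlarging
$O$, there is a lattice $\Lambda\subset A$ which is a subalgebra, and whose reduction
$\bar\Lambda$ has an exact category of modules in $\bar\cT$.
\end{thm}

\begin{proof}
Call a full lattice in $A$ an order if it is a subalgebra. The image of the unit,
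added to a small multiple of any full lattice, is an order $\Lambda_0$. Let $P$ be
the free $E$-module of rank one. For an order $\Lambda$, the module
$\Hom(P,P\ot\Lambda)$ is an order in the semisimple algebra $\End_A(P\ot A)$, so its
discriminant is integral. The functor $P\ot-$ is exact and $P$ maps onto the unit. It
follows that the index of $\Lambda_0$ in an order $\Lambda\supset\Lambda_0$ has
bounded valuation, uniformly over all extensions of $O$.

These orders are therefore the lattices $h^{-1}\Lambda_0$, where $h$ runs over the
affinoid on which $h$ is integral, $|\det h|$ is at least a fixed constant, and the
structure constants of $h^{-1}\Lambda_0$ are integral. By the maximum modulus
principle \cite[6.2.1]{BGR}, $|\det h|^{-1}$ attains its maximum. Let $\Lambda$ be a
corresponding order.

Suppose $\bar\Lambda$ has a nonzero ideal of square zero, with preimage
$I\subset\Lambda$. Then $I^2\subset\varpi\Lambda$, so $\Lambda+\varpi^{-1/2}I$ is a
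larger order, which is impossible. Thus $\bar\Lambda$ has no nonzero nilpotent
ideals. By the main theorem of \cite{CST}, such an algebra in a finite tensor category
is exact.
\end{proof}

The next statement answers Questions 5.5 and 5.3 of \cite{EG}. Uniqueness was known
when $p$ is coprime to the global dimension \cite{ENO,Et}.

\begin{cor}
Suppose that $\cC$ has a model with semisimple reduction. Then every semisimple module
category over $\cC$ has a semisimple reduction over this model. Any two models of $\cC$
with semisimple reduction become equivalent after enlarging $O$.
\end{cor}

\begin{proof}
An exact module category over a fusion category is semisimple. So the algebra
$\End_\Lambda(P\ot\Lambda)$ in Theorem \ref{modules} has semisimple reduction, and we
may assume that it is a product of matrix algebras over $O$. This proves the first claim.

Given two such models $\cT$ and $\cT'$, apply the first claim to $\cC$ as a bimodule
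category over itself. It yields a $(\cT,\cT')$-bimodule category $\mathcal N$ with
generic fibre $\cC$. Let $N\in\mathcal N$ be a lattice in $\one$. The functor
$Y\mapsto N\ot Y$ matches the indecomposable lattices of $\cT'$ with those of
$\mathcal N$, so it is an equivalence. The same holds for $X\mapsto X\ot N$. The left
action thus identifies $\cT$ with the category of right exact $\cT'$-module
endofunctors of $\cT'$, which is $\cT'$.
\end{proof}

\end{document}
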